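\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{co}[theorem]{Corollary}
\newtheorem{lm}[theorem]{Lemma}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cP}{{\cal P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Non-periodicity of the number of rings\\ of prime power order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count associative rings of order $p^n$ up to isomorphism, with $n$ fixed and the prime $p$ varying. We prove that for every sufficiently large $n$ this number is not a quasi-polynomial in $p$, and indeed is not given by any finite list of polynomials. This answers the PORC question for finite rings in the negative. The same holds for rings with identity, for nilpotent rings, and for the corresponding classes of $\F_p$-algebras. The result follows from a universality theorem, which recovers from these numbers the point count of every affine scheme of finite type over $\Z$.
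\end{abstract}

\section{Introduction}

Let $f_n(p)$ be the number of isomorphism classes of associative rings of order $p^n$. One has $f_1(p)=2$, $f_2(p)=11$ and, for odd $p$, $f_3(p)=3p+50$ \cite{ae}. The PORC question, which Higman \cite{hig} raised for groups, asks whether such a counting function is a quasi-polynomial in $p$ for each $n$. (That is, it asks for a period $\rho$ such that the function is a polynomial on each residue class modulo $\rho$.) We show that for rings the answer is no for all sufficiently large $n$. More strongly, no finite set of polynomials has the property that each value $f_n(p)$ is the value at $p$ of one of them (Corollary \ref{co:main}). The proof also covers rings with identity, nilpotent rings, and $\F_p$-algebras of each of the three kinds.

The difficulty is cancellation: one family of rings may have an irregular count while the total is regular. We therefore separate the total into finer counts before constructing any example. For large $n$, the function $f_n$ has an asymptotic expansion whose coefficients count rings of bounded length with an automorphism. We prove that these coefficients inherit any regularity of $f_n$. Repeating the argument lets us prescribe the dimensions of eigenspaces of the automorphism on extension groups, and these dimensions can encode any point-line configuration.

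The earlier exact results are all positive. Higman \cite{hig} proved that the number of algebras of a given dimension over $\F_q$ is a quasi-polynomial when associativity is not required. Eick and Wesche \cite{ew} treated nilpotent associative algebras of class two. Rings with identity of order $p^5$ were classified by Corbas and Williams \cite{cw}, and nilpotent algebras of dimension at most four by De Graaf \cite{dg}. For general $n$ there is the estimate $f_n(p)=p^{4n^3/27+O(n^{5/2})}$ of Kruse and Price \cite{kp}, whose proof was repaired by Blackburn and McLean \cite{bm}. As far as we know, the PORC question was open for each of our six classes. For groups, du Sautoy and Vaughan-Lee \cite{dv} and du Sautoy and Lee \cite{dl} found families with non-quasi-polynomial counts, but did not exclude cancellation in the total.

Several of our tools come from earlier work. Counting pairs of an algebra and an automorphism is Higman's method, which Evseev \cite{ev} combined with central extensions. The first step of our upper bound adapts the argument of Sims \cite{sims} and of \cite{kp,bm}. For $p$-groups, concentration theorems related to our Proposition \ref{prop:tail} were obtained by Su and Xia \cite{sx} and by Li and Qiao \cite{lq}. We count tuples of eigenvalues by a theorem of Kamiya, Takemura and Terao \cite{ktt}. The encoding of equations by configurations is von Staudt's, as used by Mn\"ev \cite{mnev} and by Belkale and Brosnan \cite{bb}.

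After fixing notation below, we carry out the separation in Section \ref{sec:sep}. It rests on estimates for extension groups (Section \ref{ss:ext}), an exact formula (Section \ref{ss:exact}) and an upper bound (Section \ref{ss:tail}), which are combined in Section \ref{ss:profile}. Section \ref{sec:univ} contains the universality theorem and its corollary.

\subsection{Setup and notation}

Let $\Lambda$ be the ring $\Z_p$ of $p$-adic integers or the field $\F_p$. A {\it ring} will be a finite associative $\Lambda$-algebra, not necessarily with identity. We fix a class $\cC$, consisting of all rings, the nilpotent rings, or the unital rings. Write $\len X=\log_p|X|$. From now on $f_n(p)$ counts the rings of length $n$ in $\cC$. Whenever $n$ is fixed, $p$ is assumed large in terms of $n$. We write $\GL_d$ for $\GL_d(\F_p)$.

A {\it character} of $X\in\cC$ is a ring homomorphism $\chi:X\to\F_p$. The zero map is allowed unless $\cC$ is the unital class. The character extends to a unital homomorphism on $X^+=\Lambda\oplus X$, with kernel $\m=\m_X$, and it defines a one-dimensional bimodule $F_\chi$. Put
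\[
\tilde V_\chi=\m/\m^2,\qquad V_\chi=\m/(\m^2+pX^+).
\]
Through the map $x\mapsto \bar x=x-\chi(x)$, the dual $V_\chi^*$ is the space of derivations $X\to F_\chi$. By the Chinese remainder theorem, $X\to\bigoplus_\chi V_\chi$ is onto. Let $E(X,\chi)$ be the $\F_p$-space of classes of square-zero extensions of the $\Lambda$-algebra $X$ by $F_\chi$. Such an extension lies in $\cC$ and has the same characters as $X$.

An {\it object} is a ring $X\in\cC$ together with an automorphism $g$. The {\it mass} of a collection of objects, possibly carrying further structure, is the sum of $1/|\Aut|$ over its isomorphism classes. By the class equation, the objects on a given ring have total mass one. Hence $f_n(p)$ is the mass of all objects of length $n$.

A {\it direction} of an object is a pair $(\chi,\lambda)$ with $\chi g=\chi$ and $\lambda\in\F_p^*$. It is a {\it place} if $\lambda$ is a square. For a direction we define
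\begin{align*}
S_{\chi,\lambda}(X)&=\{z\in X\cap\m:\ \m z=z\m=0,\ gz=\lambda z\},\qquad s_{\chi,\lambda}=\dim S_{\chi,\lambda},\\
d_{\chi,\lambda}(X)&=\dim\{\partial\in V_\chi^*:\ \partial g=\lambda\partial\},\\
h_{\chi,\lambda}(X)&=\dim\{\xi\in E(X,\chi):\ g^*\xi=\lambda\xi\}.
\end{align*}
We omit $\chi$ when it is clear. The spaces $S_{\chi,\lambda}$ are ideals, and their sum is direct.

Let $x_1,\dots,x_k$ be distinct places of an object $H$. Consider objects $X$ with embeddings $\F_p^{m_i}\to S_{x_i}(X)$ and an identification of $H$ with the quotient of $X$ by their images. These have mass
\begin{equation}\label{eq:mass}
p^{\,m_1h_{x_1}(H)+\cdots+m_kh_{x_k}(H)}.
\end{equation}
Indeed, \eqref{eq:mass} is the number of extension classes to which $g$ lifts with the prescribed eigenvalues. Each such extension has as many lifts of $g$ as it has automorphisms, so it contributes mass one.

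As an example, let $\cC$ be the nilpotent class and let $H=\F_p^d$, with zero multiplication and $g=\lambda$. An extension is given by a bilinear form on $H$ and, if $\Lambda=\Z_p$, a linear form describing multiplication by $p$. Thus
\begin{equation}\label{eq:ex}
h_{\lambda^2}(H)=
\begin{cases}
d^2+d&\text{if $\Lambda=\Z_p$ and $\lambda=1$},\\
d^2&\text{otherwise}.
\end{cases}
\end{equation}

Let $\cB$ be the ring of real functions of $p$ with polynomial growth, where functions agreeing for large $p$ are identified. Put $\deg f=\limsup\log_p|f(p)|$. For a subring $\cP\subseteq\cB$ put
\[
\deg_\cP f=\inf\{\deg(f-f'):f'\in\cP\}.
\]
We call $\cP$ a {\it closed class} if it contains $p^{\pm1}$, all periodic functions, and all $f$ with $\deg_\cP f=-\infty$. Expanding in $1/p$ shows that a quasi-polynomial with nonzero constituents is a unit of $\cP$. So is $\gamma=\prod_{i\ge1}(1-p^{-i})^{-1}$. The function $\deg_\cP$ is ultrametric, and $\deg_\cP(uf)=\deg u+\deg_\cP f$ if $u$ is $\gamma$ or a nonzero rational function of $p$. We fix a closed class $\cP$.

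\section{Separation of the counting function}\label{sec:sep}

\subsection{Extension groups}\label{ss:ext}

Let $H$ be a ring of length $n$ with a character $\chi$. Put $V=V_\chi$, $d=\dim V$, and
\[
\Phi=H\cap\m^2,\quad \sigma=\len\Phi,\quad \Phi_2=\m\Phi+\Phi\m,\quad \bar H=H/\Phi .
\]
Then $\bar H=V$ if $\chi=0$, and $\bar H=H^+/\m^2$ otherwise. In both cases $H\cap\m$ maps onto $V$. A bilinear form $\beta$ on $V$ gives the cocycle $\beta(\bar x,\bar y)$, and so we have maps $(V\otimes V)^*\to E(\bar H)\to E(H)$. We write $H_0\ltimes Y$ for the split square-zero extension of $H_0$ by a sum $Y$ of copies of $F_\chi$.

\begin{lm}\label{lm:ext}
{\rm (a)} The map $(V\otimes V)^*\to E(\bar H)$ is injective. The map $E(\bar H)\to E(H)$ has kernel $(\Phi/\Phi_2)^*$, and its cokernel has dimension at most $(\sigma+1)^2$.

{\rm (b)} With $n'=n-\sum_{\chi'\ne\chi}\dim V_{\chi'}$, we have
\[
\dim E(H,\chi)\le(d+1)(n'+1)+\tfrac14\min\{\sigma,n'\}^2+1 .
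\]

{\rm (c)} There is a natural isomorphism
\[
E(H\ltimes Y)\simeq E(H)\oplus(Y\otimes Y)^*\oplus\bigl(Y^*\otimes(\tilde V^*\oplus V^*)\bigr).
\]
\end{lm}

\begin{proof}
(a) The ideal $\bar H\cap\m$ has square zero, so coboundaries vanish on it. As it maps onto $V$, the first assertion follows. An extension of $\bar H$ splits over $H$ exactly when it is the pushout of $H\to\bar H$ along a bimodule map $\Phi\to F_\chi$. That map is unique, because derivations vanish on $\Phi$. This gives the kernel.

Let $X$ be an extension of $H$ by $F_\chi$, and let $\tilde\Phi$ be the preimage of $\Phi$. The class of $X$ comes from $\bar H$ whenever
\begin{equation}\label{eq:infl}
F_\chi\cap(\m_X\tilde\Phi+\tilde\Phi\m_X)=0 ,
\end{equation}
since $F_\chi$ then has a complement in $\tilde\Phi$ that is an ideal. Note that $\m_X\tilde\Phi+\tilde\Phi\m_X\subseteq\m_X^3$.

Now take $r$ classes that are independent in the cokernel, and let $X$ be the corresponding extension by $Z=F_\chi^r$. Applying the criterion to the one-dimensional quotients of $Z$ gives $Z\subseteq\m_X^3$. The $\Lambda$-module $\m_H^2$ has $\sigma+1$ generators, which can be chosen of the form $u_iv_i$ with $u_i,v_i\in\m_H$. After lifting the $u_i$ we get $\m_X^3=\sum u_i\m_X^2$, and each summand is a quotient of $\m_H^2$. So $\m_X^3$, and hence its submodule $Z$, needs at most $(\sigma+1)^2$ generators.

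(b) Let $X$ be the extension by $Z=F_\chi^r$ given by a basis of $E(H)$. A derivation $X\to F_\chi$ that is nonzero on $Z$ would split a nonzero class. Hence $Z\subseteq\m_X^2+pX^+$.

Lift the identity of the simple factor $X^+/\m_X$ of $X^+/{\rm rad}\,X^+$ to an idempotent $e$, and put $e'=1-e$. The ring $A=eX^+e$ is local, with maximal ideal $\n$ say. Let $N=eXe'Xe$. Then $Z\subseteq\n^2+N+\Lambda pe$, and the quotient of $\n$ by this sum is $V$. By Nakayama's lemma $\n=N+\sum_{i=0}^du_iA$ for some $u_i\in\n$. Therefore
\[
Z\subseteq\sum_{i=0}^d u_i\n+N+\Lambda pe .
\]
Since $e'He'$ maps onto $\bigoplus_{\chi'\ne\chi}V_{\chi'}$, the other three Peirce components of $H$ have total length at most $n'$. Each $u_i\n$ is a quotient of $\n/Z\subseteq eH^+e$, so it needs at most $n'+1$ generators. The components $eXe'\simeq eHe'$ and $e'Xe\simeq e'He$ map into $\Phi$, so $N$ needs at most $\min\{\sigma,n'\}^2/4$ generators.

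(c) Taking the preimages of $H$ and $Y$ in an extension gives three independent data. They are an extension of $H$, a bilinear form on $Y$, and an extension of the $H$-bimodule $Y$ by $F_\chi$. A bimodule extension of $F_\chi$ by $F_\chi$ is classified by the left and right actions of $\m$. These are linear forms $l,r$ on $\tilde V$, subject only to $l(p)=r(p)$. Send this pair to $(l,l-r)\in\tilde V^*\oplus V^*$.
\end{proof}

Now let $H$ be an object and let $\chi$ be invariant. Put $\eps(H)=1$ if some $g$-invariant linear form on $\tilde V$ is nonzero at $p$, and $\eps(H)=0$ otherwise. Define $\eta_\mu(H)$ by
\begin{equation}\label{eq:eta}
h_\mu(H)=\sum_{\lambda\lambda'=\mu}d_\lambda(H)d_{\lambda'}(H)+\eps(H)d_\mu(H)+\eta_\mu(H).
\end{equation}
Suppose that we are given elements $z_i\in S_{\lambda_i}(H)$ and derivations $\partial_i$ of eigenvalue $\lambda_i$ with $\partial_i(z_j)=\delta_{ij}$. Then $H=H_0\ltimes Y$, where $H_0=\bigcap\ker\partial_i$ and $Y$ is spanned by the $z_i$. In this situation $\eps(H)=\eps(H_0)$, and Lemma \ref{lm:ext}(c) gives
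\begin{equation}\label{eq:stable}
\eta_\mu(H)=\eta_\mu(H_0).
\end{equation}

\begin{lm}\label{lm:error}
For each $\ell$ there is $c(\ell)\ge2$ with the following property. If $\len H\le\sum_\lambda d_{\chi,\lambda}(H)+\ell$, then $|\eta_\mu(H)|\le c(\ell)$ for all $\mu$, and $\dim E(H,\chi')\le c(\ell)$ for all $\chi'\ne\chi$.
\end{lm}

\begin{proof}
The second assertion is Lemma \ref{lm:ext}(b) applied to $\chi'$. For the first, we have $\sigma\le\ell$, so Lemma \ref{lm:ext}(a) allows us to replace $H$ by $\bar H$. The ideal $\bar H\cap\m$ is killed by $\m$ and maps onto $V$, so $s_\lambda(\bar H)\ge d_\lambda$ for all $\lambda$. The pairing of $\bigoplus_\lambda S_\lambda(\bar H)$ with the eigenspaces of $V^*$ therefore has rank at least $\sum d_\lambda-\ell$. Hence $\bar H=H_0\ltimes Y$ with $\len H_0\le2\ell$, and \eqref{eq:stable} applies.
\end{proof}

\subsection{Via M\"obius inversion}\label{ss:exact}

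Fix $k\ge0$ and positive integers $a_1,\dots,a_k$. Put
\begin{equation}\label{eq:w}
w(X)=\prod_{i=1}^k\ \sum_{\text{places }x}p^{a_is_x(X)},\qquad
F_w(n)=\sum_{\len X=n}\frac{w(X)}{|\Aut X|}.
\end{equation}
For $k=0$ we have $F_w(n)=f_n$. The weight $w(X)$ counts the choices of places $x_i$ and of $a_i$ elements in each $S_{x_i}(X)$.

Given a direction $(\chi,\lambda)$, we write $x=(\chi,\lambda^2)$. Let $K(H)$ be the common kernel of the derivations $H\to F_\chi$ of eigenvalue $\lambda$. The {\it level} of $X$ in this direction is $\len K(X/S_x(X))$. Let $M(n,m)$ be the mass, weighted by $w$, of the objects of length $n$ with a direction for which $s_x=m$. Our aim here is an exact formula for $M(n,m)$.

A {\it marked object} is an object $H$ with a direction, places $x_1,\dots,x_k$, and $a_i$ elements of $S_{x_i}(H)$ for each $i$ with $x_i\ne x$. Let $C$ be the span of these elements, and let $a$ be the sum of the remaining $a_i$.

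Let $X$ be marked and let $Z\subseteq S_x(X)$ have dimension $m$. Since $C\cap Z=0$, we recover $X$ as a fibre product from $H=X/Z$ and the extension $X/C$ of $H/C$ by $Z$. We impose the condition $Z=S_x(X)$ by M\"obius inversion over the subspaces $Z'$ between $Z$ and $S_x(X)$. If $\dim Z'/Z=c$, then $Z$ has $p^{mc}$ complements $C'$ in $Z'$, and a chosen complement can be treated in the same way as $C$. So \eqref{eq:mass} gives
\begin{equation}\label{eq:mob}
M(n,m)=\sum_{\substack{H\text{ marked}\\ \len H=n-m}}\ \sum_{C'\subseteq S_x(H)}
\frac{(-1)^cp^{\binom c2}\,p^{m(a-c+h_x(H/(C+C')))}}{|\GL_m|\,|\Aut H|},
\end{equation}
where $c=\dim C'$. The inner sum is the contribution of those $X$ with $X/S_x(X)\simeq H$. These have level $\len K(H)$.

\begin{lm}\label{lm:core}
If $H=X/S_x(X)$ and $\len K(H)=\ell$, then the length of $H/S_{\chi,\lambda}(H)$ is bounded in terms of $\ell$.
\end{lm}

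\begin{proof}
Put $Z=S_x(X)$ and $I=X\cap\m$, and let $\tilde K$ be the preimage of $K(H)$. The maps $p$ and $g-\lambda$ send $I$ into $\tilde K$, and so does multiplication on either side by an element of $\m$. Requiring one of these maps to take its value in $Z$ therefore cuts the length of a subgroup of $I$ by at most $\ell$.

Let $P=\{z\in\tilde K\cap I:pz=0,\ gz=\lambda^2z\}$. As $\len P/Z\le\ell$, some set $U\subseteq\m$ of size at most $\ell$ has two-sided annihilator $Z$ in $P$. Let $A$ consist of the $y\in I$ for which $py$, $gy-\lambda y$, $Uy$ and $yU$ lie in $Z$. It has bounded colength. For $y,y'\in A$ and $u\in U$ we have
\[
yy'\in P,\qquad u(yy')=(uy)y'=0,\qquad (yy')u=y(y'u)=0 .
\]
Hence $AA\subseteq Z$. The $\Lambda$-module $\m$ is generated by $A$ and a bounded set $U'$. The $y\in A$ with $U'y,\,yU'\subseteq Z$ form a subgroup of bounded colength, and it maps into $S_{\chi,\lambda}(H)$.
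\end{proof}

For a marked object $H$, pair $S_{\chi,\lambda}(H)$ with the derivations of eigenvalue $\lambda$ that vanish on $C$. Let $e$ be the rank of this pairing. A choice of $e$ dual pairs gives $H=H_0\ltimes Y$, where $\dim Y=e$ and $H_0$ is a marked object with zero pairing. There are $|\GL_e|\,p^{eb}$ such choices, where $b=s_\lambda(H_0)+d_\lambda(H_0/C)$. Thus \eqref{eq:mob} becomes a sum over $H_0$ and $e\ge0$, with $|\Aut H|$ replaced by $|\Aut H_0|\,|\GL_e|\,p^{eb}$. Moreover $K(H)=K(H_0)$. By Lemma \ref{lm:core}, we need keep only the $H_0$ whose length is at most a certain function of $w$ and $\ell=\len K(H_0)$.

Classify $C'$ by $C_0'=C'\cap H_0$ and by the dimension $r$ of its projection to $Y$. If $\lambda\ne1$, only $r=0$ occurs. If $\lambda=1$, the number of $C'$ with these invariants is
\[
\frac{|\GL_e|}{|\GL_r|\,|\GL_{e-r}|}\;p^{\,r(s_x(H_0)-\dim C_0')-r(e-r)} .
\]
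In both cases $H/(C+C')\simeq H_1\ltimes F_\chi^{e-r}$, where $H_1=H_0/(C+C'_0)$.

Put $d_1=d_\lambda(H_1)$ and $d=e-r+d_1$. Put $\eps=\eps(H_1)$ if $\lambda=1$, and $\eps=0$ otherwise. By \eqref{eq:eta} and \eqref{eq:stable}, the number $h_x(H/(C+C'))-d^2-\eps d$ depends only on $H_1$. Also
\[
\frac1{|\GL_{d-d_1}|}=\frac1{|\GL_d|}\prod_{i=0}^{d_1-1}p^{d-i-1}(p^{d-i}-1),
\]
and the right side vanishes for $0\le d<d_1$. Finally,
\begin{equation}\label{eq:j}
j:=n-m-d=\len H_0+r-d_1\ge\ell+r .
\end{equation}
For a given $j$, both $r$ and $\len H_0$ are therefore bounded. Collecting the terms with the same $j$ and $\eps$, we arrive at the following formula.

\begin{prop}\label{prop:exact}
There are Laurent polynomials $P_{j,\eps}\in\cB[u^{\pm1},v^{\pm1}]$, for $j\ge0$ and $\eps\in\{0,1\}$, such that for all $n\ge m\ge0$,
\[
M(n,m)=\sum_{j=0}^{n-m}\sum_{\eps}G_{j,\eps}(n-m-j,\,m),\qquad
G_{j,\eps}(d,m)=\frac{p^{m(d^2+\eps d)}P_{j,\eps}(p^d,p^m)}{|\GL_d|\,|\GL_m|}.
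\]
\end{prop}

In example \eqref{eq:ex} with $w=1$, the terms with $j=0$ come from $H_0=0$. They give $(P_{0,0},P_{0,1})=(p-1,0)$ for $\Lambda=\F_p$, and $(p-2,1)$ for $\Lambda=\Z_p$.

\subsection{Via Sims' method}\label{ss:tail}

We next show that objects of large level are rare.

\begin{prop}\label{prop:tail}
For every $B>0$ there is $\ell_0$ such that the following holds for all large $n$. The number of objects of length $n$ having no direction of level at most $\ell_0$ has degree at most $4n^3/27-Bn^2$.
\end{prop}

\begin{proof}
Call a family {\it negligible} if its size has degree at most $4n^3/27-Bn^2$. Say that a choice {\it costs} $t$ if it can be made in $O_n(p^t)$ ways. An element costs at most $n$. A subgroup, a composition series or an endomorphism costs at most $n^2$.

Let $J$ be the radical of $X$. In this proof we put
\[
\Phi=J^2+pJ,\quad V=J/\Phi,\quad Z=\{z\in\Phi:pz=0,\ Jz=zJ=0\},
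\]
and we let $\tau,d,\sigma,m$ be the lengths of $X/J$, $V$, $\Phi/Z$, $Z$. For large $p$ the semisimple ring $X/J$ has two generators. Indeed, each simple factor has two, and scalar shifts of one of them separate the factors.

At cost $O(n^2)$ we fix the additive group, $g$, the subgroups above, and lifts $x_1,\dots,x_d$ of a basis of $V$. We also fix lifts of the two generators, together with their left and right multiplications. This determines the subring $R$ that they generate, and every product with a factor in $R$. Since $X=R+J$, only the multiplication of $J$ remains to be chosen.

{\it Step 1.} Put $N=\len J^2$ and $W=J^2/(J^3+pJ^2)$. Fix $J^2$, $J^3$ and a composition series of $J^2$ refining the powers of $J$. Divide the $x_i$ into $O(n^{1/3})$ blocks of size $O(n^{2/3})$. For each pair of blocks, fix the subspace of $W$ spanned by the products of two elements of their union. This costs $O(n^{8/3})$. Let $k$ be the least codimension of these subspaces. Each product $x_ix_j$ now costs at most $N-k$.

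Adding at most $2k$ further $x_i$ to a best pair of blocks, we obtain a set $U$ whose products span $W$. The subring $R_U$ generated by $U$ satisfies $J^2=R_U^2+J^3$. Using $JR_U^i=(JR_U)R_U^{i-1}$ we get $J^i=R_U^i+J^{i+1}$ for all $i\ge2$, and so $J^2\subseteq R_U$.

It follows that the multiplication is determined by the $x_ix_j$ and the left action of $U$ on $J^2$. These data give the left action of $R_U$ on $J$, and then $x_i(uy)=(x_iu)y$ gives the rest. The action of each $u\in U$ on $J^2$ is strictly triangular. So the total cost is at most
\[
d^2(N-k')+k'N^2+O(n^{8/3}),\qquad k'=\min\{k,d/2\}.
\]
Put $y=d/n$ and $t=2k'/d\in[0,1]$. As $N\le n-d$, the main term is at most $n^3$ times
\[
(1-t)\,y^2(1-y)+t\,(y/2-y^3).
\]
Here $y^2(1-y)\le4/27$, with equality only at $y=2/3$, while $y/2-y^3\le1/(3\sqrt6)<4/27$. Consequently, for any fixed $\delta>0$ we may discard a negligible family and assume that $k$, $|d-2n/3|$ and $n-d-N$ are at most $\delta n$. The group $\Phi/J^2$ is then generated by at most $\delta n$ of the $px_i$. Adding these $x_i$ to $U$, we get $\Phi\subseteq R_U$ and $|U|\le4\delta n$.

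{\it Step 2.} Put $t=\lfloor n/200\rfloor$ and suppose that $\sigma\ge t$. We count these rings afresh. The left and right actions of $U$ on $J$ cost at most $8\delta n^3$, and they determine all products with a factor in $\Phi$. Choose a set $U'$ of at most $t$ of the $x_i$ such that
\[
Z'=\{z\in\Phi:pz=0,\ U'z=zU'=0\}
\]
has colength at least $t$ in $\Phi$. Once the $x_ix_j$ with a factor in $U'$ are chosen, the identities
\begin{equation}\label{eq:assoc}
u(x_ix_j)=(ux_i)x_j,\quad (x_ix_j)u=x_i(x_ju),\quad p(x_ix_j)=(px_i)x_j
\end{equation}
for $u\in U'$ determine the other $x_ix_j$ modulo $Z'$. The cost is at most
\[
d^2(n-d)-t(d-t)^2+8\delta n^3+O(n^2).
\]
For small $\delta$ this family is negligible, so we may assume $\sigma\le n/200$.

{\it Step 3.} We count once more. Choose a new set $U\subseteq J$ of size at most $3\sigma$ with two properties. First, $UU$ and $pU$ generate the group $\Phi/Z$. Second, $Z$ is the set of elements of $\Phi$ killed by $p$ and, on both sides, by $U$.

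Fix the left and right actions of $U$ on $\Phi$, which vanish on $Z$. Fix also the products $ux_i$ and $x_iu$ modulo $Z$. This costs at most $12\sigma^2n+O(n^2)$. By associativity it determines all products with a factor in $\Phi$. Then \eqref{eq:assoc} determines every $x_ix_j$ modulo $Z$. The total cost is at most
\[
md^2+12\sigma^2n+O(n^2)\le\tfrac4{27}n^3-\bigl(\tfrac4{27}-\tfrac{12}{200}\bigr)(\tau+\sigma)n^2+O(n^2).
\]
So we may assume that $\tau+\sigma$ is bounded in terms of $B$.

{\it Step 4.} The data fixed in Step 3 now cost $O(n^2)$. Two multiplications with the same data differ by a bilinear map $\beta:V\times V\to Z$ such that, for $a\in R$,
\begin{gather*}
\beta(gx,gy)=g\beta(x,y),\qquad \beta(ax,y)=a\beta(x,y),\\
\beta(xa,y)=\beta(x,ay),\qquad \beta(x,ya)=\beta(x,y)a .
\end{gather*}
Outside a negligible family, the solution space has dimension at least $4n^3/27-B'n^2$, where $B'$ depends only on $B$. Then $d,m\ge n/4$, and each of the four systems, for a given $a$, has rank at most $B'n^2$.

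Triangularize, over $\bar\F_p$, the operators acting on two of the three factors of $V^*\otimes V^*\otimes Z$. The system becomes block triangular, with at least $n^2/16$ diagonal blocks. Up to a nonzero factor, each block is the operator on the third factor minus a scalar. Hence $g$ and the two multiplications by $a$ differ from scalars by operators of rank at most $16B'$, on $V$ and on $Z$.

For large $n$ these scalars are unique, so they lie in $\F_p$. They satisfy the four systems themselves, since otherwise some rank would be $md^2-O(n^2)$. Thus $g$ has scalars $\lambda$ on $V$ and $\lambda^2$ on $Z$, and $a$ has a single scalar $\chi(a)$. By uniqueness, $\chi$ defines a $g$-invariant character of $X$, and $\chi(1)=1$ in the unital case.

As $R$ has two generators, $Z_0=Z\cap S_{\chi,\lambda^2}(X)$ has bounded colength in $\Phi$. The group $K(X/Z_0)$ is generated by the elements $px$, $gx-\lambda x$ and $xy-\chi(x)y-\chi(y)x$. The group $X$ is generated by $J$ and $\tau$ elements of $R$, so by the rank bounds these elements generate a group of bounded length modulo $\Phi$. Hence $K(X/Z_0)$ has bounded length, and so has its image $K(X/S_{\chi,\lambda^2}(X))$.
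\end{proof}

Put $G_{j,\eps}[n]=\sum_{d+m=n}G_{j,\eps}(d,m)$. We claim that for every $B$, every sufficiently large $\ell_0$ and all large $n$,
\begin{equation}\label{eq:asym}
\deg\Bigl(F_w(n)-\sum_{j\le\ell_0}\sum_\eps G_{j,\eps}[n-j]\Bigr)\le\tfrac4{27}n^3-Bn^2 .
\end{equation}
To see this, consider the part of $\sum_mM(n,m)$ that comes from levels at most $\ell_0$. By \eqref{eq:j} it includes all terms with $j\le\ell_0$. Its terms with given $d$ and $m$ have degree at most $md^2+O(n^2)$, with an absolute constant once $n$ is large. The terms with $j>\ell_0$ have $d+m<n-\ell_0$, so they are negligible for large $\ell_0$.

This part counts each object once for each direction of level at most $\ell_0$. The directions with $d_{\chi,\lambda}(X)\le n/2$ are negligible, because then $md^2\le n^3/8$. An object has at most one direction with $d_{\chi,\lambda}(X)>n/2$. Since $w\le p^{O(n)}$, Proposition \ref{prop:tail} now gives \eqref{eq:asym}.

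\subsection{Masses of objects with a given profile}\label{ss:profile}

It remains to exclude cancellation within a single sum $G_{j,\eps}[n]$.

\begin{lm}\label{lm:theta}
Let $\eps\in\{0,1\}$ and $P=\sum c_{ab}u^av^b\in\cB[u^{\pm1},v^{\pm1}]$, and put
\[
G[n]=\sum_{d+m=n}\frac{p^{m(d^2+\eps d)}P(p^d,p^m)}{|\GL_d|\,|\GL_m|},\qquad
T_\eps(n)=\frac{4n^3}{27}+\frac{(2\eps-5)n^2}9 .
\]
Then $\deg G[n]\le T_\eps(n)+O(n)$. If some $c_{ab}$ is not in $\cP$, then $\deg_\cP G[n]=T_\eps(n)+O(n)$ for all large $n$.
\end{lm}

\begin{proof}
Write $n=3k+\rho$ with $\rho\in\{0,1,2\}$ fixed, and put $d=2k-i$, $m=k+\rho+i$. Then
\[
m(d^2+\eps d)-d^2-m^2=F(k)-kQ(i)+R(i),
\]
where $F(k)=T_\eps(n)+O(n)$, $Q(i)=3i^2+(4\rho-\eps-2)i$, and $R$ is a monic cubic independent of $k$. Since $i\le2k$, we have $-kQ(i)+R(i)\le-ki^2/2$ once $|i|$ and $k$ are large. This proves the first assertion.

For the second, we may delete the coefficients that lie in $\cP$. Euler's identity gives
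\[
\frac1{|\GL_d|}=\gamma\,p^{-d^2}\sum_{r\ge0}\gamma_rp^{-rd},\qquad
\gamma_r=\frac{(-1)^r}{(p-1)\cdots(p^r-1)} .
\]
For an integer $N$, let $\Gamma_N$ be the finite sum of the terms
\[
c_{ab}\,\gamma_r\gamma_{r'}\,p^{R(i)+(r-a)i+(b-r')(\rho+i)}
\]
over all $i,a,b\in\Z$ and $r,r'\ge0$ with $Q(i)+2r+r'-2a-b=N$. It does not depend on $k$, and it vanishes for very negative $N$. By the estimate above, for each fixed $N_0$ we have
\begin{equation}\label{eq:gamma}
\deg\Bigl(\gamma^{-2}p^{-F(k)}G[n]-\sum_{N\le N_0}\Gamma_Np^{-kN}\Bigr)\le-k(N_0+1)+O(1).
\end{equation}
It suffices to find one $\Gamma_N\notin\cP$, for we can then apply \eqref{eq:gamma} with $N_0$ the least such $N$.

Among the monomials of $P$, choose $(a,b)$ with $2a+b$ maximal and, subject to this, $b-a$ maximal. Take $N=Q(J)-2a-b$ with $J$ large. Every term of $\Gamma_N$ has $-J-O(1)\le i\le J$. The terms with $i=J$ have $r=r'=0$ and come from monomials with the same maximal value of $2a+b$. The chosen monomial gives a term with
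\[
\deg_\cP=R(J)+(b-a)J+O(1),
\]
and the others with $i=J$ are smaller by at least $J-O(1)$. As $\deg\gamma_r=-r(r+1)/2$, a term with $i<J$ has degree at most
\[
R(i)+i^2/2+O(J)\le R(J)-2J^2 .
\]
So one term strictly dominates, and $\Gamma_N\notin\cP$.
\end{proof}

Suppose now that $F_w(n)\in\cP$ for infinitely many $n$. Then every $P_{j,\eps}$ has its coefficients in $\cP$. Otherwise, choose an exception with $2j-\eps$ minimal. We have
\[
T_\eps(n-j)=\tfrac4{27}n^3-\tfrac19\bigl(5+2(2j-\eps)\bigr)n^2+O(n),
\]
and the numbers $2j-\eps$ are distinct. So Lemma \ref{lm:theta} and \eqref{eq:asym} give $\deg_\cP F_w(n)=T_\eps(n-j)+O(n)$ for all large $n$, a contradiction.

Proposition \ref{prop:exact} is exact, so we conclude that $M(n,m)\in\cP$ for {\it all} $n$ and $m$. Each place is $(\chi,\lambda^2)$ for exactly two directions. Hence $\frac12\sum_mp^{am}M(n,m)$ equals $F_{w'}(n)$, where $w'$ has one more factor, with exponent $a$. By induction on the number of factors, if $f_n\in\cP$ for infinitely many $n$, then $F_w(n)\in\cP$ for all $w$ and all $n$.

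Fix $n$. By Vandermonde's determinant, the functions $s\mapsto p^{as}$ with $a\ge1$ span all functions $\{0,\dots,n\}\to\Q(p)$. So we may replace $w$ by any polynomial in the numbers $\#\{x:s_x(X)=s\}$, $s\ge1$. These numbers are bounded independently of $p$. We may therefore replace $w$ by any $\Q(p)$-valued function of the multiset of nonzero $s_x(X)$.

One such function is the number of choices of distinct places $x_i$ and embeddings $\F_p^{m_i}\to S_{x_i}(X)$, for given $m_i\ge1$. Using it in length $n+\sum m_i$, we see from \eqref{eq:mass} that
\[
\sum_{\len H=n}\frac1{|\Aut H|}\sum_{x_1,\dots,x_k\ \text{distinct}}\ \prod_i p^{m_ih_{x_i}(H)}\in\cP .
\]
Splitting an unrestricted sum according to which places coincide, we can drop the word ``distinct''. This is \eqref{eq:w} with $h_x$ in place of $s_x$. By Lemma \ref{lm:ext}(b), $\sum_xh_x(H)$ is bounded in terms of $n$, so the same interpolation applies again.

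Call the multiset of nonzero $h_x(H)$, over all places $x$, the {\it profile} of $H$. The outcome of this section is the following.

\begin{theorem}\label{th:profile}
Suppose that $f_n\in\cP$ for infinitely many $n$. Then for every $n$ and every set $\Omega$ of multisets, the mass of the objects of length $n$ with profile in $\Omega$ belongs to $\cP$.
\end{theorem}

\section{Universality of the counting function}\label{sec:univ}

We first illustrate how a profile can detect incidence. In example \eqref{eq:ex}, all extensions came from forms of degree at most two. Consider instead an $\F_p$-algebra $V\oplus W$ of cube zero, whose multiplication is dual to an inclusion $W^*\subseteq V^*\otimes V^*$. It has further extensions, in which the triple product is a form in
\begin{equation}\label{eq:Sigma}
\Sigma=(W^*\otimes V^*)\cap(V^*\otimes W^*).
\end{equation}
Let $V=A\oplus B$, and let $W^*$ be spanned by $\omega\otimes\xi$ and $\xi'\otimes\omega'$, with nonzero $\xi,\xi'\in A^*$ and $\omega,\omega'\in B^*$. Then $\Sigma$ has a nonzero element in $B^*\otimes A^*\otimes B^*$ exactly when $\xi$ and $\xi'$ are the same point of $\PP(A^*)$. This observation leads to our main theorem.

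\begin{theorem}\label{th:main}
Let $\cP$ be a closed class containing $f_n$ for infinitely many $n$. Then $\cP$ contains the function $p\mapsto|Y(\F_p)|$ for every affine scheme $Y$ of finite type over $\Z$.
\end{theorem}

The proof goes through the next proposition. Let $I$ be a finite set with $|I|\ge4$, and let $L$ be a set of three-element subsets of $I$. Let $\nu_a(p)$ be the number of injections $I\to\PP^{a-1}(\F_p)$ that send each member of $L$ to a collinear triple.

\begin{prop}\label{prop:conf}
Under the hypothesis of Theorem \ref{th:main}, $\nu_a\in\cP$ for all large $a$.
\end{prop}

\begin{proof}
In the lattice with basis $\alpha$ and $\beta_i$ $(i\in I\cup L)$, let $T$ consist of $0$, $\alpha$, all $\beta_i$, and all $\beta_i+\beta_j$, including $2\beta_i$. Put $\kappa=1$ for the unital class and $\kappa=0$ otherwise. Put $\eps_0=1$ if $\Lambda=\Z_p$ and $\kappa=0$, and $\eps_0=0$ otherwise. Let $\ell=2|I\cup L|+\kappa$, and let $c=c(\ell)$ be as in Lemma \ref{lm:error}.

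We choose positive integers $D_t$ for $t\in T$. For an unordered pair $\{t,t'\}$, with $t=t'$ allowed, put $\pi_{tt'}=(2-\delta_{tt'})D_tD_{t'}$, and add $\eps_0D_t$ if the pair is $\{t,0\}$. Distinct sets of pairs have sums that differ by a nonconstant polynomial in the $D_t$. Take $D_\alpha=a$ large and let the other $D_t$ increase rapidly, with $D=D_0$ chosen last. Then any two of these sums differ by more than $2c+\ell^2+\ell$. Below, $O(\cdot)$ is uniform in $D$ and $p$. Put
\[
n=\sum_tD_t+\ell,\qquad v_u=\sum_{\{t,t'\}:\ t+t'=u}\pi_{tt'}\quad(u\in T+T).
\]
Let $\Omega$ be the set of multisets that have one entry $h(u)$ with $|h(u)-v_u|\le c$ for each $u\in T+T$, have all other entries at most $c$, and satisfy
\begin{equation}\label{eq:Omega}
h(u)-v_u=
\begin{cases}
-2& u=\alpha+\beta_i,\ \ i\in I\cup L,\\
1& u=\alpha+2\beta_i,\ \ i\in I,\\
0& u=\alpha+\beta_i+\beta_j,\ \ i\ne j\text{ in }I,\\
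1& u=\alpha+\beta_i+\beta_l,\ \ i\in l\in L.
\end{cases}
\end{equation}
We determine the objects $H$ of length $n$ with profile in $\Omega$. Let $(\chi_u,\mu_u)$ be the place giving the entry $h(u)$. Put $\chi=\chi_0$, and use the notation of Section \ref{ss:ext}.

{\it Step 1: the eigenvalues on $V$.} Lemma \ref{lm:ext}(b) gives
\[
D^2-c\le\dim E(H,\chi)\le(n+1)^2+1-\tfrac34\sigma n .
\]
Since $n=D+O(1)$, we get $\sigma=O(1)$ and $\dim V=n-O(1)$. Moreover $g^*-\mu_0$ has rank $O(n)$ on $E(H)$, and hence on $(V\otimes V)^*$ by Lemma \ref{lm:ext}(a). Triangularizing one tensor factor, as in the proof of Proposition \ref{prop:tail}, we find $\theta\in\F_p^*$ with $\theta^2=\mu_0$ and $d_\theta=n-O(1)$.

By Lemma \ref{lm:error}, $\chi_t=\chi$ for $t\in T$. With $\eps=\eps(H)$, the same lemma gives
\[
h_{\theta^2}=d_\theta^2+\eps\delta_{\theta,1}d_\theta+O(1),\qquad
h_\mu=(2d_{\mu/\theta}+\eps\delta_{\mu,\theta})\,d_\theta+O(1)\quad(\mu\ne\theta^2).
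\]
Comparing the first formula with $v_0=D^2+\eps_0D$ shows that $d_\theta=D$ and $\eps\delta_{\theta,1}=\eps_0$. For a square $\mu\ne\theta^2$, the profile says that $h_\mu=2D_tD+O(1)$ if $\mu=\mu_t$ with $t\in T$, and that $h_\mu=O(1)$ otherwise. We draw three conclusions:
\begin{itemize}
\item $\lambda_t=\mu_t/\theta$ satisfies $d_{\lambda_t}=D_t$ for every $t\in T$;
\item any other $\lambda$ with $d_\lambda>0$ has $\lambda/\theta$ a nonsquare, and these $d_\lambda$ sum to at most $\ell$;
\item $\eps=0$ if $\theta$ is a square different from $1$.
\end{itemize}
Lemma \ref{lm:error} now applies with the constant $c$, so $\chi_u=\chi$ for all $u$. By \eqref{eq:eta}, the sum of the $\pi_{tt'}$ with $\lambda_t\lambda_{t'}=\mu_u$ is within $2c+\ell^2+\ell$ of $v_u$. By the choice of the $D_t$, it follows that $\lambda_t\lambda_{t'}=\mu_u$ exactly when $t+t'=u$. Hence
\[
\lambda_t=\theta\psi(t),\qquad \mu_u=\theta^2\psi(u),
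\]
where $\psi$ is a homomorphism from the lattice to the group of squares in $\F_p^*$ that is injective on $T+T$.

{\it Step 2: the multiplication.} By the first line of \eqref{eq:Omega}, the kernel of $(V\otimes V)^*\to E(H)$ has an eigenspace of dimension at least two for each $\mu_{\alpha+\beta_i}$. So $\len\Phi/\Phi_2\ge2|I\cup L|$. On the other hand, $\len\bar H\ge\sum D_t+\kappa$. These two bounds add up to $n$, so equality holds throughout.

Therefore $\Phi_2=0$ and $\bar H=\F_p^\kappa\ltimes V$, and $V=\bigoplus_tV_t$ with $g=\lambda_t$ on $V_t$. Write $W=\Phi$, $A=V_\alpha$ and $B_i=V_{\beta_i}$. A form in the kernel above is a coboundary, so it factors through the multiplication $V\otimes V\to W$. Counting dimensions, we see that the multiplication is onto and that the kernel is $W^*$. Since $\alpha+\beta_i$ is a sum of two elements of $T$ in only one way,
\begin{equation}\label{eq:W}
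W^*=\bigoplus_iW_i^*,\qquad W_i^*\subseteq(A^*\otimes B_i^*)\oplus(B_i^*\otimes A^*),\qquad\dim W_i^*=2 .
\end{equation}

Let $X$ be an extension of $H$ by $F_\chi$, and put $N=X\cap\m_X$. Then $\tilde\Phi=N^2+F_\chi$ contains $pN$, and so $\m_X\tilde\Phi+\tilde\Phi\m_X=N^3$. The triple product on $N$ is a form in the space $\Sigma$ of \eqref{eq:Sigma}. By \eqref{eq:infl} and Lemma \ref{lm:ext}, we obtain an equivariant exact sequence
\begin{equation}\label{eq:seq}
0\to W^*\to(V\otimes V)^*\oplus(V^*)^{\eps_0}\oplus E(\F_p^\kappa)\to E(H)\to\Sigma ,
\end{equation}
in which $g$ acts trivially on $E(\F_p^\kappa)$. By \eqref{eq:W}, an element of $\Sigma$ has components only in the spaces $B_k^*\otimes A^*\otimes B_l^*$ and $A^*\otimes B_k^*\otimes A^*$.

{\it Step 3: $\theta=1$.} At least three $i\in I$ have $\mu_{\alpha+2\beta_i}\ne1$. For these $i$, the second line of \eqref{eq:Omega} and \eqref{eq:seq} show that $\mu_{\alpha+2\beta_i}$ is an eigenvalue on $\Sigma$. Thus $\theta=\psi(2\beta_i-t_i)$, where $t_i$ has the form $\beta_k+\beta_l$ or $\alpha+\beta_k$.

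Two such indices $i\ne j$ have $t_i$ and $t_j$ of the same form, and $\psi(2\beta_i+t_j)=\psi(2\beta_j+t_i)$. After cancelling $\alpha$ if it occurs, both arguments lie in $T+T$, so they are equal. This forces $t_i=2\beta_i$, and hence $\theta=1$.

Now $g$ has no common eigenvalue on $\bar H$ and $W$. So $H=\F_p^\kappa\oplus V\oplus W$ as a group with operator $g$. Thus $H$ is the $\F_p$-algebra defined by \eqref{eq:W}, with an identity adjoined if $\kappa=1$, and $g$ is given by $\psi$.

{\it Step 4: the incidences.} Conversely, take any $\psi$ as in Step 1 and any subspaces \eqref{eq:W}, and form this object. The last map in \eqref{eq:seq} is onto, because a form in $\Sigma$ defines products $W\times V\to\F_p$ and $V\times W\to\F_p$ that give an associative extension. Also $g$ acts semisimply on $E(H)$, since its order is prime to $p$.

By Lemma \ref{lm:error} and \eqref{eq:seq}, all conditions of $\Omega$ hold, except perhaps the last three lines of \eqref{eq:Omega}. Put $\Sigma_{ij}=(W_i^*\otimes B_j^*)\cap(B_i^*\otimes W_j^*)$, a subspace of $B_i^*\otimes A^*\otimes B_j^*$. Those three lines say that
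\[
\dim\Sigma_{ii}=1,\qquad \Sigma_{ij}=0,\qquad \dim\Sigma_{il}+\dim\Sigma_{li}=1
\]
for $i\ne j$ in $I$ and for $i\in l\in L$.

If $\Sigma_{ii}\ne0$, then $W_i^*$ meets both summands in \eqref{eq:W}, and so meets each in a line. Comparing the two factorizations of an element of $\Sigma_{ii}$, we find that the first condition means
\[
W_i^*=\langle\omega_i\otimes\xi_i,\ \xi_i\otimes\omega_i'\rangle
\]
for unique points $\xi_i\in\PP(A^*)$ and $\omega_i,\omega_i'\in\PP(B_i^*)$. For any other index $j$ we then have
\[
\Sigma_{ij}\simeq\{\omega\in B_j^*:\xi_i\otimes\omega\in W_j^*\},\qquad
\Sigma_{ji}\simeq\{\omega\in B_j^*:\omega\otimes\xi_i\in W_j^*\}.
\]
The second condition therefore says that the $\xi_i$ are distinct.

The third condition gives three pairwise independent rank one tensors in the plane $W_l^*$, one for each $i\in l$. Two of them lie in the same summand of \eqref{eq:W} and span $W_l^*$. The third is a combination of these two with nonzero coefficients, and it has rank one only if their factors in $B_l^*$ are proportional. So the third condition holds exactly when the $\xi_i$ with $i\in l$ span a two-dimensional space $P_l$, and $W_l^*$ is $P_l\otimes\omega$ or $\omega\otimes P_l$ for some $\omega\in\PP(B_l^*)$.

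{\it Step 5: the mass.} The $D_t$ are distinct, so $H$ determines $\psi$. For a given $\psi$, the isomorphisms between our objects are induced by $\prod_t\GL(V_t)$. Hence the objects with profile in $\Omega$ have mass
\begin{equation}\label{eq:final}
\Psi(p)\,\nu_a(p)\,
\frac{\prod_{i\in I}|\PP(B_i^*)|^2\ \prod_{l\in L}2|\PP(B_l^*)|}{\prod_{t}|\GL_{D_t}|},
\end{equation}
where $\Psi(p)$ is the number of choices for $\psi$.

By \cite[Theorem 2.4]{ktt}, the number of points of $(\Z/q\Z)^r$ at which finitely many given nonzero integral linear forms are all nonzero is a monic quasi-polynomial in $q$ of degree $r$. Apply this with $q=(p-1)/2$ and the forms $u-u'$, for $u\ne u'$ in $T+T$. It shows that $\Psi$ is a unit of $\cP$. The fraction in \eqref{eq:final} is also a unit, and \eqref{eq:final} lies in $\cP$ by Theorem \ref{th:profile}. So $\nu_a\in\cP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
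Consider any finite system of equalities, inequalities, collinearities and non-collinearities among points of $\PP^{a-1}$ that forces at least four of the points to be distinct. Its number of solutions lies in $\cP$ for large $a$. To see this, split the solutions according to which points coincide, remove the non-collinearities by inclusion-exclusion, and apply Proposition \ref{prop:conf}.

We build such a system from $Y$. Take non-collinear points $O,Q_1,Q_2$, a third point $Q_3$ on the line $Q_1Q_2$, and a third point $O'$ on the line $OQ_3$. The number of such frames is a nonzero polynomial in $p$. A frame gives affine coordinates on its plane, with $O=(0,0)$, $O'=(1,1)$, and $Q_1,Q_2$ at infinity on the axes.

Represent $x\in\F_p$ by the point $(x,x)$ of $OQ_3\setminus\{Q_3\}$. The point $(x,y)$ is then specified by two collinearities, with $(x,x),Q_2$ and with $(y,y),Q_1$. The relation $z=xy$ says that $(0,0),(1,x),(y,z)$ are collinear. The relation $z=x+y$ says that $(0,x),(y,z),Q_3$ are collinear.

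After adding variables, $Y$ is defined by relations of these two kinds together with equations $x=0$ and $x=1$. The resulting system has exactly $|Y(\F_p)|$ solutions for each frame. Hence $|Y(\F_p)|\in\cP$.
\end{proof}

\begin{co}\label{co:main}
There is $n_0$ such that the following holds for each of the six classes and every $n\ge n_0$. No finite set of polynomials $P_1,\dots,P_r$ satisfies $f_n(p)\in\{P_1(p),\dots,P_r(p)\}$ for all large primes $p$. In particular, $f_n$ is not a quasi-polynomial.
\end{co}

\begin{proof}
Let $\cP_0$ be the ring of Laurent polynomials in $p$ whose coefficients are functions of $p$ taking finitely many values. Let $\cP$ consist of the $f$ with $\deg_{\cP_0}f=-\infty$. This is a closed class, and it contains every function given by finitely many polynomials.

If the assertion failed for infinitely many $n$, then $\cP$ would contain the number $p-a_p$ of solutions of $y^2=x^3-x$ over $\F_p$. So $a_p=L(p)+O(1)$, where for each $p$ the Laurent polynomial $L$ is taken from a fixed finite list. By Hasse's bound $|a_p|\le2\sqrt p$, each $L$ used infinitely often has degree at most zero. Thus $a_p$ would be bounded.

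However, $|a_p|=2u$ when $p=u^2+v^2$ with $u$ odd and positive. These values are unbounded, because the arguments of Gaussian primes are equidistributed \cite{hecke}.
\end{proof}

We close with a remark on the scope of the result. Restricting $q$ to primes shows that, for $n\ge n_0$, the number of $n$-dimensional associative $\F_q$-algebras is not a quasi-polynomial in $q$. The same is true of unital algebras and of nilpotent algebras. We have not computed $n_0$, and the argument does not identify the smallest $n$ at which quasi-polynomiality fails.

\end{document}
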